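\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\H{\mathbf{H}}
\def\I{\mathbf{I}}
\def\bY{\mathbf{Y}}
\def\bc{\mathbf{c}}
\DeclareMathOperator{\Span}{Span}

\begin{document}

\title[Sets with nontrivial additive energy]
{Structure of sets with nontrivial additive energy in abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a large finite set $A$ in an arbitrary abelian group, with
additive energy at least $|A|^{2+\eps}$, has $|A|^{\eps-\delta}$ elements in a
generalised arithmetic progression of rank at most $(\log|A|)^{1+\delta}$ with
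all sides of length $3$. Here $\delta>0$ is arbitrarily small, and apart from
$\delta$ both exponents are best possible. In particular, this applies to all
sets of integers with $|A+A|\le|A|^{2-\eps}$. We obtain the same result for
higher energies and deduce a mean value theorem for exponential sums over
arbitrary sets. The proof is based on Shannon entropy and random linear forms.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on additive energy and dimension}

Let $A$ be a finite nonempty subset of an abelian group $G$. For an integer
$k\ge1$, the \emph{additive energy} $E_k(A)$ is the number of solutions to
$$
a_1+\ldots+a_k=a_{k+1}+\ldots+a_{2k},\qquad a_1,\ldots,a_{2k}\in A.
$$
Thus $|A|^k\le E_k(A)\le|A|^{2k-1}$, where the lower bound comes from the
diagonal solutions. The Cauchy inequality gives
\begin{equation}\label{eq:CS}
E_2(A)\ge |A|^4/|A\pm A|.
\end{equation}

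A finite set $\Lambda\subseteq G$ is \emph{dissociated} if its $2^{|\Lambda|}$
subset sums are distinct. The \emph{additive dimension} $\dim B$ of a finite
set $B$ is the largest size of a dissociated subset of $B$. If $\Lambda$ is a
maximal dissociated subset of $B$, then
\begin{equation}\label{eq:span}
B\subseteq\Span\Lambda=
\Bigl\{\sum_{x\in\Lambda}\eps_xx~:~\eps_x\in\{-1,0,1\}\Bigr\}.
\end{equation}
So $B$ lies in a generalised arithmetic progression of rank at most $\dim B$
and of size at most $3^{\dim B}$. In particular, $\dim B\ge\log|B|/\log3$.

\subsection{Motivation}

A basic problem of additive combinatorics is to describe the sets whose energy
is larger than the diagonal contribution. Write $E_2(A)=|A|^3/K$.
Sanders~\cite{San1} has found a subset of $A$ of size at least $cK^{-1/3}|A|$
in the span of $O(K\log|A|)$ elements, see also~\cite{SchShk,ShkYek}. When $K$
is a power of $|A|$, so is the number of generators.

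Much smaller dimension comes from the Balog--Szemer\'edi--Gowers
theorem~\cite{BaSz,Gow} combined with Freiman's theorem. The strongest form of
the latter for general groups that we know of is due to Raghavan~\cite{Rag},
who improves the bounds of~\cite{San2}. It loses a factor
$\exp(O(\log K\log\log K))$ in the size of the subset, and so it is nontrivial
in the range
\begin{equation}\label{eq:old range}
E_2(A)\ge|A|^{3-c/\log\log|A|}.
\end{equation}
In groups of bounded exponent, Gowers, Green, Manners and
Tao~\cite{GGMT1,GGMT2} have reduced the loss to a power of $K$, which covers
$E_2(A)\ge|A|^{3-c}$ for a small $c>0$.

More recently, Cohen and Zakharov~\cite{CoZa} have treated all sets of
\emph{moderate doubling} $|A+A|\le|A|^{2-\eps}$ in $\F_2^n$. They show that
such sets have polynomially large intersection with a translate of a subspace
of dimension $O_\eps(\log|A|)$. We are not aware of any comparable result in
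the literature for $\Z$ or $\Z/p\Z$.

Here we work in an arbitrary abelian group and replace~\eqref{eq:old range} by
\begin{equation}\label{eq:new range}
E_2(A)\ge|A|^{2+\eps}
\end{equation}
for any fixed $\eps>0$. By~\eqref{eq:CS}, this includes all sets of moderate
doubling.

\subsection{Our results}

We show that any power saving or excess of this kind is accounted for by a
subset of almost logarithmic dimension.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $\delta>0$ be fixed, and let $N$ be sufficiently large in
terms of $k$ and $\delta$. Then every nonempty set $A$ of at most $N$ elements
of an abelian group has a subset $B$ with
$$
\dim B\le(\log N)^{1+\delta}\qquad\text{and}\qquad
E_k(A)\le N^\delta|A|^k|B|^{k-1}.
$$
\end{theorem}

Taking $k=2$ and $N=|A|$, we obtain the following.

\begin{cor}\label{cor:doubling}
Let $\eps>\delta>0$ be fixed and let $|A|$ be sufficiently large. If $A$
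satisfies~\eqref{eq:new range}, and in particular if $|A+A|$ or $|A-A|$ is at
most $|A|^{2-\eps}$, then there is $\Lambda\subseteq A$ with
$$
|\Lambda|\le(\log|A|)^{1+\delta}\qquad\text{and}\qquad
|A\cap\Span\Lambda|\ge|A|^{\eps-\delta}.
$$
\end{cor}

We see in Section~\ref{sec:comments} that the exponents are optimal up to
$\delta$. Theorem~\ref{thm:main} also yields a mean value theorem for
exponential sums with arbitrary weights.

\begin{theorem}\label{thm:mean}
Let $k\ge2$ and $\delta>0$ be fixed and let $N$ be sufficiently large. Let
$A\subseteq\Z$ with $|A|\le N$, and assume that each $B\subseteq A$ with
$\dim B\le(\log N)^{1+\delta}$ has at most $M$ elements. Then for any complex
numbers $w_a$ we have
$$
\int_0^1\Bigl|\sum_{a\in A}w_ae^{2\pi ia\alpha}\Bigr|^{2k}d\alpha
\le N^\delta M^{k-1}\Bigl(\sum_{a\in A}|w_a|^2\Bigr)^k.
$$
\end{theorem}

To prove Theorem~\ref{thm:main}, we first construct a random vector $X\in A^m$
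of large entropy, all of whose subset sums have small entropy. We then
maximise the entropy of $X$, penalised by the entropy of random linear forms
in $X$ modulo a set of polynomial growth. At the maximum, different forms are
almost independent, while their sum is hardly larger than a single form. This
produces a further set of polynomial growth and contradicts maximality, unless
the penalty is already negligible.

The use of an extremal entropy functional follows~\cite{GGMT1}. Obtaining
approximate independence by conditioning is a familiar device, see for
example~\cite{RaTa}. The sources of other ideas are given where they are used.

\section{Preparation}

\subsection{Notation}

We put $L=\log N$ and always assume that $L$ is large. The symbols $O$, $\ll$
and $o$ refer to $L\to\infty$. They may depend on the fixed parameters, but
never on $G$ or $A$. For $V\subseteq G$ we write $nV$ for the $n$-fold sumset.

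All random variables take finitely many values. We write $\H$ for Shannon
entropy and $\I$ for mutual information, and use their standard properties,
including the inequalities of Fano and Pinsker, as in~\cite{CoTh}. The sum of
$n$ independent copies of $Z$ is denoted by $S_n(Z)$.

\subsection{Sets of polynomial growth}

We call $V\subseteq G$ \emph{symmetric} if $V$ is finite and $0\in V=-V$. A
symmetric set is a \emph{$D$-set} if
$$
|nV|\le(n+1)^D,\qquad n=1,2,\ldots.
$$
The sum of a $D$-set and a $D'$-set is a $(D+D')$-set. If $V$ is a $D$-set,
then $tV$ is an $O(D\log2t)$-set.

Our first statement is a simple case of the covering argument of
Chang~\cite{Chang}.

\begin{lemma}\label{lem:chang}
If $W$ is symmetric and $|dW|<2^d$, then $W$ is a $2d$-set. If $B$ lies in a
translate of a $D$-set with $D\ge2$, then $\dim B\ll D\log D$.
\end{lemma}

\begin{proof}
The subset sums of $d$ elements of $W$ lie in $dW$, so $\dim W<d$.
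By~\eqref{eq:span} we have $|nW|\le(2n+1)^d\le(n+1)^{2d}$. Next, if
$B\subseteq x+V$, then the subset sums of $d$ elements of $B$ lie in
$\{0,x,\ldots,dx\}+dV$. Hence $d=\dim B$ satisfies $2^d\le(d+1)^{D+1}$.
\end{proof}

We say that a random variable $U$ \emph{absorbs} a symmetric set $W$ with
error $\kappa$ if $U$ is uniform on a symmetric set $Q$ with
$|Q+W|\le e^\kappa|Q|$.

\begin{lemma}\label{lem:absorb}
Let $V$ be a $D$-set and let $s\ge1$ be an integer. For some $1\le t\le s$,
the uniform random variable on $tV$ absorbs $V$ with error $Ds^{-1}\log(s+2)$.
\end{lemma}

\begin{proof}
The product of $|(t+1)V|/|tV|$ over $1\le t\le s$ is at most $(s+2)^D$.
\end{proof}

\subsection{Entropy in the presence of noise}

For $G$-valued random variables $Z$ and $U$, with $U$ independent of $(Z,Y)$,
we define
$$
\H_U(Z\mid Y)=\H(Z+U\mid Y)-\H(U)=\I(Z;Z+U\mid Y).
$$
One may think of this as the entropy of $Z$ modulo the support of $U$. We call
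$U$ the \emph{noise} and $Z+U$ an \emph{observation} of $Z$. Different
observations always use independent copies of the noise, independent of
everything else. For any further random variable $R$ we have
\begin{equation}\label{eq:chain}
\I(R;Z+U\mid Y)=\H_U(Z\mid Y)-\H_U(Z\mid Y,R).
\end{equation}
Thus $\H_U$ decreases under conditioning. Also, the left-hand side
of~\eqref{eq:chain} is at most $\H_U(Z\mid Y)$, with equality if $Z$ is a
function of $(Y,R)$.

We say that $Y$ \emph{locates} $Z$ within $W$ if $Z\in f(Y)+W$ almost surely,
for some function $f$.

\begin{lemma}\label{lem:noise}
Let $U$ absorb $W$ with error $\kappa$.
\begin{enumerate}
\item[(i)] If $Y$ locates $Z$ within $W$, then $\H_U(Z\mid Y)\le\kappa$.
\item[(ii)] Let $Z=\sum_ta_tZ_t$ with integers $a_t$, and let $U'$ take values
in a symmetric set $V$ with $(\sum_t|a_t|)V\subseteq W$. Then
$$
\H_U(Z\mid Y)\le\sum_t\H_{U'}(Z_t\mid Y)+\kappa.
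$$
\item[(iii)] If both $(Y,Y_1)$ and $(Y,Y_2)$ locate $Z$ within $W$, then
$$
\H_U(Z\mid Y)\le\I(Y_1;Y_2\mid Y)+2\kappa.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
In~(i), given $Y$, the variable $Z+U$ lies in a translate of $Q+W$, and the
bound follows. By~(i) and~\eqref{eq:chain}, whenever $(Y,Y_1)$ locates $Z$
within $W$ we have
$$
\H_U(Z\mid Y)\le\I(Y_1;Z+U\mid Y)+\kappa.
$$
For~(ii) we let $Y_1$ be the list of observations $Z_t+U'$ and bound the
mutual information by the chain rule and~\eqref{eq:chain}. For~(iii) we note
that
$$
\I(Y_1;Z+U\mid Y)\le\I(Y_1;Y_2\mid Y)+\H_U(Z\mid Y,Y_2),
$$
and apply~(i) again.
\end{proof}

We also need the inequality of Kaimanovich and Vershik~\cite{KaVe}.

\begin{lemma}\label{lem:KV}
For independent $R_1,R_2,R_3$ we have
\begin{equation}\label{eq:KV}
\H(R_1+R_2+R_3)-\H(R_2+R_3)\le\H(R_1+R_2)-\H(R_2).
\end{equation}
If $(Z_i,Y_i)$ are independent copies of $(Z,Y)$, then
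$$
g(n)=\H_U(Z_1+\ldots+Z_n\mid Y_1,\ldots,Y_n)
$$
is nondecreasing and concave, $g(0)=0$, and
\begin{equation}\label{eq:incr}
\I(Z_1;Z_1+\ldots+Z_n+U\mid Y_1,\ldots,Y_n)=g(n)-g(n-1)\le g(n)/n.
\end{equation}
\end{lemma}

\begin{proof}
The two sides of~\eqref{eq:KV} are $\I(R_1;R_1+R_2+R_3)$ and
$\I(R_1;R_1+R_2)$, so this is the data processing inequality. The identity
in~\eqref{eq:incr} follows from independence. It shows that the increments of
$g$ are nonnegative and, by data processing again, nonincreasing.
\end{proof}

\subsection{Random vectors with concentrated subset sums}

The following result is the only place where the energy is used.

\begin{lemma}\label{lem:vector}
Let $k\ge2$ and $T\ge1$ be integers, $|A|\le N$ and $E_k(A)=|A|^kM^{k-1}$.
There are a positive integer $m$, bounded in terms of $k$ and $T$, a random
vector $X\in A^m$ and a random variable $Y$ such that
$$
\H(X\mid Y)\ge m\log M-\frac{mL}{T}\qquad\text{and}\qquad
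\H\Bigl(\sum_{i\in I}X_i\Bigm|Y\Bigr)\le\frac{mL}{T}
$$
for every $I\subseteq\{1,\ldots,m\}$.
\end{lemma}

\begin{proof}
Put $F(n)=\log E_n(A)-n\log|A|$. Then $0\le F(n)\le nL$, $F(1)=0$ and
$F(k)=(k-1)\log M$. Since $E_n(A)$ is the $2n$-th moment of the Fourier
transform of the indicator function of $A$, the function $F$ is convex. Hence
$F(n+1)-F(n)\ge\log M$ for $n\ge k$. We apply the pigeonhole principle to the
numbers $F(n)/n\in[0,L]$ with $n=2^ik$, $i\ge T$. This gives such an $n$,
bounded in terms of $k$ and $T$, with
\begin{equation}\label{eq:F}
F(2n)-2F(n)\le nL/(2^TT).
\end{equation}

Let $(X_1,\ldots,X_{2n})$ be a uniformly random solution counted by $E_n(A)$.
For $0\le j\le n$ put
$$
\Sigma_j=X_1+\ldots+X_j,\qquad
u(j)=\H(X_1,\ldots,X_j\mid X_{j+1},\ldots,X_{2n}).
$$
The increments $u(j)-u(j-1)=\H(X_j\mid X_{j+1},\ldots,X_{2n})$ are
nondecreasing, as $X_1,\ldots,X_n$ may be permuted. So $u$ is convex, and
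$0\le u(j)\le jL$.

The tail $(X_{j+1},\ldots,X_{2n})$ determines $\Sigma_j$, and given $\Sigma_j$
it is independent of $(X_1,\ldots,X_j)$. Therefore
$$
u(j)=\H(X_1,\ldots,X_j\mid\Sigma_j),\qquad \H(\Sigma_j)\le j\log|A|-u(j).
$$
Two copies of the tail, conditionally independent given $\Sigma_j$, form after
rearrangement a solution counted by $E_{2n-j}(A)$. Computing their joint
entropy, we obtain
\begin{align*}
\log E_{2n-j}(A)&\ge2\bigl(\log E_n(A)-u(j)\bigr)-\H(\Sigma_j)\\
&\ge2\log E_n(A)-u(j)-j\log|A|.
\end{align*}
Together with~\eqref{eq:F} this implies
\begin{equation}\label{eq:u}
u(j)\ge2F(n)-F(2n-j)\ge j\log M-nL/(2^TT).
\end{equation}

Since $u(j)/j\in[0,L]$, one of the even numbers $m=n/2^i$, $0\le i<T$,
satisfies $u(m)-2u(m/2)\le mL/T$. We take $X=(X_1,\ldots,X_m)$ and
$Y=\Sigma_m$. Then $\H(X\mid Y)=u(m)$, and the first bound follows
from~\eqref{eq:u}.

Now let $\Sigma_I=\sum_{i\in I}X_i$. Both $Y$ and $\Sigma_I$ are determined by
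those of the $2n$ coordinates which lie outside $I$. The same holds with
$\{1,\ldots,m\}\setminus I$ in place of $I$. By the chain rule and convexity,
$$
\H(X\mid Y,\Sigma_I)\ge u(|I|)+u(m-|I|)\ge2u(m/2).
$$
Hence $\H(\Sigma_I\mid Y)\le u(m)-2u(m/2)\le mL/T$.
\end{proof}

\subsection{From slow growth to polynomial growth}

Our main tool locates a random variable within a set of polynomial growth. The
cost is a fraction of the entropy of a sum of boundedly many of its copies.
Conditioning a summand on a long sum, and the passage to almost periods at the
end of the proof, also appear in~\cite{Rag}.

\begin{lemma}\label{lem:growth}
For every $0<\eta\le1/20$ there is a positive integer $r$, depending only on
$\eta$, with the following property. Let $m$ be fixed, let $L$ be large and
let $L^{1+10\eta}\le D\le L^2$. Suppose that $U$ takes values in a $D$-set $V$
and that $Z$ takes at most $e^{mL}$ values. Then there are an
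$O(D\log^2L)$-set $W$ and a random variable $Z^*$ such that
$$
Z-Z^*\in W\qquad\text{and}\qquad\I(Z;Z^*)\le\tfrac14\H_U(S_r(Z))+O(1).
$$
The implied constants depend only on $\eta$ and $m$.
\end{lemma}

\begin{proof}
Let $b_j=2^{\eta j}/j^2$. Choose $j_0\ge2$, depending only on $\eta$, so that
$b_j\ge1$ and $b_{j+1}\ge(1+\eta/2)b_j$ for $j\ge j_0$, and
\begin{equation}\label{eq:tail}
\sum_{i\ge2j_0}\frac{288}{\eta i^2}\le\frac14.
\end{equation}
Put
$$
r=4^{j_0},\qquad h=\H_U(S_r(Z))+1\ll L,\qquad\beta_j=hb_j.
$$
Fix $K=2^\ell\in[L^{10},2L^{10})$ and $\kappa=K^{-2}$.

Starting from $V_0=V$, we apply Lemma~\ref{lem:absorb} with
$s=\lceil L^{24}\rceil$ repeatedly. For $j=1,\ldots,\ell$ this gives a
multiple $V_j$ of $KV_{j-1}$ such that the uniform variable $U_j$ on $V_j$
absorbs $KV_{j-1}$ with error $\kappa$. Indeed, all these sets are of the form
$tV$ with $\log t\ll\log^2L$, and so they are $O(D\log^2L)$-sets.

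For a random variable $Y$ jointly distributed with $Z$, we take independent
copies $(Z_i,Y_i)$ of $(Z,Y)$ and define
$$
e_j(Y)=\H_{U_j}(Z_1+\ldots+Z_{2^j}\mid Y_1,\ldots,Y_{2^j}).
$$

\emph{One refinement.}
Let $2j_0\le i<\ell$, $a=\lfloor i/2\rfloor$, $b=i-a$ and $n=2^a$. We identify
$(Z,Y)$ with $(Z_1,Y_1)$ and replace $Y$ by
$$
Y'=(Y_1,\ldots,Y_n,\,Z_1+\ldots+Z_n+U_i).
$$
No $e_j$ increases. By~\eqref{eq:incr} and Lemma~\ref{lem:noise}(ii),
\begin{equation}\label{eq:cost}
\I(Z;Y')-\I(Z;Y)\le(e_a(Y)+\kappa)/n.
\end{equation}
We claim that
\begin{equation}\label{eq:gain}
e_b(Y)-e_b(Y')\ge\bigl(e_{i+1}(Y)-e_i(Y)\bigr)/n-2\kappa.
\end{equation}

To see this, realise $2^b$ independent copies of $(Z,Y')$ by an array
$(Z_{s,t},Y_{s,t})$, $s\le2^b$, $t\le n$. Let $\bY$ be the list of all
$Y_{s,t}$. Let $R=\sum_sZ_{s,1}$, let $R'$ be the sum of the other $Z_{s,t}$,
and let $\Gamma$ be the sum of the $2^b$ copies of $U_i$ involved. The copies
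of $Y'$ determine $\bY$ and $R+R'+\Gamma$. Hence
\begin{align*}
e_b(Y)-e_b(Y')&\ge\I(R+U_b;R+R'+\Gamma\mid\bY)\\
&\ge\H(R+R'+\Gamma\mid\bY)-\H(R'+\Gamma-U_b\mid\bY).
\end{align*}
Since $\Gamma$ has $U_i$ as a summand and $U_i$ absorbs $V_b$, we see
from~\eqref{eq:KV} that deleting $-U_b$ lowers the last entropy by at most
$\kappa$. Let $g$ be the function of Lemma~\ref{lem:KV} with noise $\Gamma$.
By concavity,
$$
e_b(Y)-e_b(Y')+\kappa\ge g(2^i)-g(2^i-2^b)\ge
\bigl(g(2^{i+1})-g(2^i)\bigr)/n.
$$
Data processing gives $g(2^i)\le e_i(Y)$. As $\Gamma\in KV_i$,
Lemma~\ref{lem:noise}(ii) gives $g(2^{i+1})\ge e_{i+1}(Y)-\kappa$. This
proves~\eqref{eq:gain}.

\emph{Iteration.}
We begin with a constant $Y$. Then $e_j(Y)\le h\le\beta_j$ for
$j_0\le j\le2j_0$. For $i=2j_0,\ldots,\ell-1$ in turn, suppose that
$e_j(Y)\le\beta_j$ for $j_0\le j\le i$. We repeat the above refinement as long
as $e_{i+1}(Y)>\beta_{i+1}$.

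By~\eqref{eq:gain}, each refinement lowers $e_b(Y)\in[0,\beta_b]$ by at least
$\eta\beta_i/(4n)$. By~\eqref{eq:cost}, it raises $\I(Z;Y)$ by at most
$2\beta_a/n$. So this stage terminates, and during it $\I(Z;Y)$ grows by at
most
$$
\frac{4n\beta_b}{\eta\beta_i}\cdot\frac{2\beta_a}{n}
=\frac{8hi^2}{\eta a^2b^2}\le\frac{288h}{\eta i^2}.
$$
Recalling~\eqref{eq:tail}, we end with a variable $Y$ for which
\begin{equation}\label{eq:final Y}
\I(Z;Y)\le h/4,\qquad e_\ell(Y)\le hK^\eta\ll D.
\end{equation}

\emph{Almost periods.}
Let $\Theta=Z_2+\ldots+Z_K+U_\ell$. By~\eqref{eq:incr} and~\eqref{eq:final Y},
\begin{align*}
\I(Z;Z+\Theta\mid Y,Y_2,\ldots,Y_K)&\ll D/K\ll L^{-8},\\
\H(\Theta\mid Y_2,\ldots,Y_K)&\le e_\ell(Y)+\H(U_\ell)\ll D\log^2L.
\end{align*}
By the Markov inequality, we can fix values of $Y_2,\ldots,Y_K$ for which both
bounds still hold, with larger constants. Let $\nu$ be the resulting law of
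$\Theta$. Write $\nu_x$ for its translate by $x$ and $\|\cdot\|$ for the total
variation distance. Define the symmetric set
$$
W=\{x\in G~:~\|\nu_x-\nu\|\le L^{-3}\}.
$$

Let $Z'$ be a copy of $Z$, conditionally independent of $Z$ given $Y$. By the
Pinsker inequality, the mean of $\|\nu_Z-\nu_{Z'}\|$ is $O(L^{-4})$. Thus
$Z-Z'\notin W$ with probability $O(1/L)$. We put $Z^*=Z$ on this event and
$Z^*=Z'$ otherwise. By the Fano inequality,
$$
\I(Z;Z^*)\le\I(Z;Z')+\H(Z^*\mid Z')\le h/4+O(1).
$$

It remains to bound the growth of $W$. Put $H=\H(\nu)+1$ and
$$
Q=\{x\in G~:~\nu(x)\ge e^{-4H}\}.
$$
Then $|Q|\le e^{4H}$ and $\nu(Q)\ge3/4$. Let $d=\lceil12H\rceil\ll D\log^2L$.
For $x\in dW$ we have $\|\nu_x-\nu\|\le dL^{-3}\le1/4$, so $\nu(Q-x)\ge1/2$
and hence $x\in Q-Q$. Therefore $|dW|\le e^{8H}<2^d$, and $W$ is a $2d$-set by
Lemma~\ref{lem:chang}.
\end{proof}

\section{Proofs of the main results}

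\subsection{Proof of Theorem~\ref{thm:main}}

We may assume that $\delta<1$. Put $\eta=\delta/20$ and $\theta=\delta/(4k)$,
and let $r$ be as in Lemma~\ref{lem:growth}. Define
$$
\zeta=\frac1{10r},\qquad\lambda=\frac4\zeta,
$$
and then choose integers $J$ and $T$ with
$$
(1+\zeta)^J>3(J+1),\qquad T\ge\bigl(2\lambda(J+1)^2+2\bigr)/\theta.
$$
Write $E_k(A)=|A|^kM^{k-1}$ and let $m$ be given by Lemma~\ref{lem:vector}.
All of $r,\zeta,\lambda,J,T,m$ are bounded in terms of $k$ and $\delta$.

\subsubsection*{Random linear forms}
A random vector in $\Z^m$ has \emph{order $0$} if its entries are independent
and equal to $-1,0,1$ with probabilities $1/4,1/2,1/4$. It has \emph{order $j$}
if it is distributed as the sum of $2^j$ independent vectors of order $0$.

If $\xi$ is an entry of a vector of order $0$, then any $\{-1,0,1\}$-valued
variable $d$ with a symmetric law is a difference $\xi_1-\xi_2$ of two
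dependent copies of $\xi$. Indeed, if $d=0$ take $\xi_1=\xi_2$ with the law of
$\xi$. If $d\ne0$, take $(\xi_1,\xi_2)$ equal to $(d,0)$ or $(0,-d)$ with
equal probabilities.

We apply this to the signed binary digits of the entries of a vector $c$ of
order $j$, much as in the treatment of dilates by Bukh~\cite{Bukh}. It follows
that
\begin{equation}\label{eq:digits}
c=\sum_{t=0}^j2^t(c_t'-c_t''),
\end{equation}
where each of the dependent vectors $c_t'$, $c_t''$ has order $0$.

\subsubsection*{An extremal state}
Let $q=\lfloor\log\log L\rfloor$ and
$$
D_i=L^{1+10\eta}(\log L)^{5i},\qquad0\le i\le q,
$$
so that $D_q\le L^{1+11\eta}$. A \emph{state of level $i$} is a pair $(X,U)$,
where $X$ is a random vector in $A^m$ and $U$ is uniform on a $D_i$-set. Its
\emph{value} is
$$
\H(X)-\lambda\sum_{j=0}^J\psi_j,\qquad\psi_j=\H_U(c\cdot X\mid c),
$$
where $c$ has order $j$ and is independent of $X$. Let $\Phi_i$ be the
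supremum of the values of states of level $i$. Then
$0\le\Phi_0\le\ldots\le\Phi_q\le mL$.

Take $U=0$ and condition the vector of Lemma~\ref{lem:vector} on the value of
$Y$. A linear form with coefficients at most $2^j$ in absolute value is an
integer combination of $2(j+1)$ subset sums. So, averaging over the values of
$Y$, we get
$$
\Phi_0\ge m\log M-\bigl(1+2\lambda(J+1)^2\bigr)mL/T.
$$

Choose $i<q$ with $\Phi_{i+1}-\Phi_i\le mL/q=o(L)$. From now on $(X,U)$ is a
fixed state of level $i$ and of value at least $\Phi_i-1$. We write $D=D_i$
and denote the support of $U$ by $V$. By the choice of $T$,
\begin{equation}\label{eq:HX}
\H(X)\ge m(\log M-\theta L).
\end{equation}

Call a set $W$ \emph{admissible} if it is a $D(\log L)^{7/2}$-set containing
$V$. Lemma~\ref{lem:absorb} with $s=\lceil L^3\rceil$ then gives a noise $U[W]$
which absorbs $W$ with error $1$ and is uniform on a $D_{i+1}$-set. In
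particular, we put
$$
U^+=U[2^{J+2}V].
$$
Its support $V^+$ is an $O(D\log L)$-set.

Let $Y$ be any random variable jointly distributed with $X$. To each value $y$
of $Y$ assign an admissible set $W_y$, and put $U_y=U[W_y]$. For $c$ of order
$j\le J$, independent of $(X,Y)$, let $\psi_j'$ be the average of
$\H_{U_y}(c\cdot X\mid c,Y=y)$ over $y$. Comparing the states $(X|Y=y,\,U_y)$
with $\Phi_{i+1}$, we derive
$$
\H(X\mid Y)-\lambda\sum_{j=0}^J\psi_j'\le
\H(X)-\lambda\sum_{j=0}^J\psi_j+o(L).
$$
Also $\psi_j'\le\psi_j+1$ for each $j$, by Lemma~\ref{lem:noise}(ii). Hence
\begin{equation}\label{eq:stable}
\psi_j'\ge\psi_j-\I(X;Y)/\lambda-o(L),\qquad0\le j\le J.
\end{equation}

Our goal is to show that
\begin{equation}\label{eq:goal}
\psi_0<\theta L.
\end{equation}
Suppose that this is false.

\subsubsection*{Almost independent forms}
Use~\eqref{eq:stable} with a constant $Y$ and the noise $U^+$,
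and then~\eqref{eq:digits} and Lemma~\ref{lem:noise}(ii). This gives
$$
\psi_J\le2(J+1)\psi_0+o(L)\le3(J+1)\psi_0.
$$
By the choice of $J$, there is a least $j<J$ with
$\psi_{j+1}\le(1+\zeta)\psi_j$. We put $e=\psi_j$, so that
$e\ge\psi_0\ge\theta L$.

Let $c_1,c_2,c_3$ be vectors of order $j$, independent of each other and of
$X$. Write
$$
\bc=(c_1,c_2,c_3),\qquad Z_t=c_t\cdot X,\qquad O_t=Z_t+U.
$$
As the sum of two of these vectors has order $j+1$, we have
\begin{equation}\label{eq:sum}
\H_U(Z_t\mid\bc)=e,\qquad\H_U(Z_s+Z_t\mid\bc)\le(1+\zeta)e\quad(s\ne t).
\end{equation}

We claim that if $s\le3$ and $(R,\bc)$ locates each of $Z_1,\ldots,Z_s$ within
a fixed admissible set $W$, then
\begin{equation}\label{eq:indep}
\I(X;R\mid\bc)\ge(s-\zeta)e.
\end{equation}
Indeed, let $\widetilde O_t=Z_t+U[W]$. The list of pairs
$(c_v,\widetilde O_v)$, $v<t$, is independent of $c_t$, and its mutual
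information with $X$ is at most $(t-1)(e+1)$. So by~\eqref{eq:stable} and the
chain rule,
$$
\I(X;\widetilde O_1,\ldots,\widetilde O_s\mid\bc)\ge se-3e/\lambda-o(L).
$$
By Lemma~\ref{lem:noise}(i), the left-hand side is at most
$\I(X;R\mid\bc)+s$. Since $3/\lambda<\zeta$ and $e\ge\theta L$, the claim
follows.

\subsubsection*{Small doubling on fibres}
We now adapt the entropic Balog--Szemer\'edi--Gowers argument
of~\cite{GGMT1,Tao} to the presence of noise. Let
$$
C=Z_1+Z_2+U,\qquad Y_0=(c_1,c_2,C).
$$
The pair $(C,Z_2+U^+)$ locates both $Z_1$ and $Z_2$ within $V+V^+$. Thus
by~\eqref{eq:sum} and~\eqref{eq:indep},
\begin{equation}\label{eq:fibre}
\H_{U^+}(Z_2\mid Y_0)=\I(X;C,Z_2+U^+\mid\bc)-\I(X;C\mid\bc)\ge(1-2\zeta)e.
\end{equation}
Also $\H_{U^+}(Z_2\mid Y_0)\le e+1$ by Lemma~\ref{lem:noise}(ii).

Let $X'$ be a copy of $X$, conditionally independent of $X$ given $Y_0$. Put
$Z_t'=c_t\cdot X'$ and $O_t'=Z_t'+U$ for $t=1,2$. Since
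$Z_1+Z_2-Z_1'-Z_2'\in2V$, each of the pairs $(O_1,O_2')$ and $(O_1',O_2)$
locates $Z_1-Z_2'$ within $4V$.

We have $\H(O_t\mid\bc)=\H(O_t'\mid\bc)=e+\H(U)$, and~\eqref{eq:indep} gives
$$
\H(O_1,O_2\mid\bc)=\H(O_1',O_2'\mid\bc)\ge(2-\zeta)e+2\H(U).
$$
Moreover, by data processing,
$$
\I(O_1,O_2;O_1',O_2'\mid\bc)\le\I(X;C\mid\bc)\le(1+\zeta)e.
$$
The last two bounds show that the four observations have joint entropy at
least $(3-3\zeta)e+4\H(U)$, given $\bc$. Consequently
$$
\I(O_1,O_2';O_1',O_2\mid\bc)\le(1+3\zeta)e,
$$
and Lemma~\ref{lem:noise}(iii) yields
\begin{equation}\label{eq:BSG}
\H_{U^+}(Z_1-Z_2'\mid Y_0)\le(1+3\zeta)e+2.
\end{equation}

For a value $y$ of $Y_0$, let $P_y$ and $Q_y$ be the independent variables
obtained by conditioning $Z_1$ and $Z_2'$ on $Y_0=y$. As $V^+$ is symmetric,
$\H_{U^+}(-Q_y)=\H_{U^+}(Q_y)$. Repeated use of~\eqref{eq:KV} gives
\begin{align*}
\H_{U^+}(S_r(P_y))&\le\H_{U^+}(S_r(P_y)-Q_y)\\
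&\le\H_{U^+}(Q_y)+r\bigl(\H_{U^+}(P_y-Q_y)-\H_{U^+}(Q_y)\bigr).
\end{align*}
By~\eqref{eq:fibre} and~\eqref{eq:BSG}, the average of this over $y$ is at most
$$
e+1+r(5\zeta e+2)\le2e.
$$

\subsubsection*{The contradiction}
We apply Lemma~\ref{lem:growth} to each $P_y$, with the noise $U^+$. We obtain
$O(D\log^3L)$-sets $W_y$ and a random variable $Z^*$ with
$$
Z_1-Z^*\in W_{Y_0},\qquad\I(Z_1;Z^*\mid Y_0)\le e/2+O(1).
$$
We take $Z^*$ conditionally independent of everything else, given $(Z_1,Y_0)$.
Then $Y=(Y_0,Z^*)$ satisfies
\begin{equation}\label{eq:upper}
\I(X;Y\mid\bc)=\I(X;Y)\le(3/2+\zeta)e+O(1),
\end{equation}
and $c_3$ is independent of $(X,Y)$.

Let $O=Z_1+Z_3+U$. For each value of $Y$, both $O$ and $O_3$ locate $Z_3$
within the admissible set $W_{Y_0}+V$. We apply Lemma~\ref{lem:noise}(iii) for
each value of $Y$, and then~\eqref{eq:stable} and~\eqref{eq:upper}. This gives
$$
\I(O;O_3\mid Y,\bc)\ge e-2e/\lambda-o(L)\ge(1-\zeta)e.
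$$
The observations $O$ and $O_3$ are conditionally independent given
$(X,Y,\bc)$. So, using~\eqref{eq:sum}, we get
\begin{align*}
\I(X;O,O_3\mid Y,\bc)&=\H_U(Z_1+Z_3\mid Y,\bc)+\H_U(Z_3\mid Y,\bc)\\
&\qquad-\I(O;O_3\mid Y,\bc)\le(1+2\zeta)e.
\end{align*}
On the other hand, $(C,O,O_3)$ locates each of $Z_1,Z_2,Z_3$ within $3V$.
By~\eqref{eq:indep} we have $\I(X;Y,O,O_3\mid\bc)\ge(3-\zeta)e$, and hence
$$
\I(X;Y\mid\bc)\ge(2-3\zeta)e.
$$
As $\zeta\le1/10$ and $e\ge\theta L$, this contradicts~\eqref{eq:upper}. Thus
\eqref{eq:goal} holds.

\subsubsection*{Conclusion}
By~\eqref{eq:HX}, some coordinate $X_v$ has entropy at least $\log M-\theta L$.
The coupling used for~\eqref{eq:digits} gives vectors $c',c''$ of order $0$
which agree outside the $v$-th entry and differ there by $\pm1$. Then
$X_v=\pm(c'\cdot X-c''\cdot X)$. By Lemma~\ref{lem:noise}(ii)
and~\eqref{eq:goal},
$$
\H_{U^+}(X_v)\le2\psi_0+1\le3\theta L.
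$$
Therefore
$$
\H(X_v\mid X_v+U^+)\ge\log M-4\theta L.
$$
Given $X_v+U^+=x$, the variable $X_v$ lies in $A\cap(x+V^+)$. So for some $x$
the set $B=A\cap(x+V^+)$ has at least $MN^{-\delta/k}$ elements, which implies
$E_k(A)\le N^\delta|A|^k|B|^{k-1}$. Finally, $V^+$ is a $D_q$-set, and
Lemma~\ref{lem:chang} gives
$$
\dim B\ll L^{1+11\eta}\log L=o(L^{1+\delta}).
$$
The theorem follows.

\subsection{Proof of Theorem~\ref{thm:mean}}

We normalise the weights so that $\sum_a|w_a|^2=1$. For $j\ge0$ with
$2^j\le N$, let
$$
A_j=\{a\in A~:~2^{-j-1}<|w_a|\le2^{-j}\}.
$$
Then $|A_j|\le4^{j+1}$. By orthogonality and Theorem~\ref{thm:main} with
$\delta/2$ in place of $\delta$,
$$
\int_0^1\Bigl|\sum_{a\in A_j}w_ae^{2\pi ia\alpha}\Bigr|^{2k}d\alpha
\le4^{-jk}E_k(A_j)\le4^kN^{\delta/2}M^{k-1}.
$$
The remaining weights are less than $1/N$ in absolute value, so they
contribute at most $1$ to the exponential sum. There are $O(\log N)$ sets
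$A_j$, and the Minkowski inequality completes the proof.

\section{Comments}\label{sec:comments}

Since $|B|\le3^{\dim B}$, a subset of polynomial size has dimension
$\gg\log N$. So the exponent $1+\delta$ in Corollary~\ref{cor:doubling} cannot
be replaced by a number less than $1$.

The power of $|B|$ in Theorem~\ref{thm:main} is also optimal. Let
$e_0,\ldots,e_s$ be the standard basis of $\Z^{s+1}$ and let
$$
A=\{e_i+te_0~:~1\le i\le s,\ 1\le t\le M\}.
$$
Then $E_k(A)\gg|A|^kM^{k-1}$ and $|A+A|\ll|A|^2/M$, while $|B|\le M\dim B$ for
every $B\subseteq A$. Replacing the basis by rapidly growing integers gives
such an example in $\Z$.

Our proof places $B$ in a translate of a $(\log N)^{1+\delta}$-set. We do not
know whether an $O_{k,\delta}(\log N)$-set always suffices. For sets of
moderate doubling in $\F_2^n$ a bound of this strength is given
in~\cite{CoZa}, and in that case it is sharper than ours. The factor
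$(\log N)^\delta$ comes mainly from the growth rate $2^{\eta j}$ allowed in
the proof of Lemma~\ref{lem:growth}.

It would also be interesting to let $k$ grow with $N$, as is needed when mean
values are applied to very short exponential sums. The number $m$ in
Lemma~\ref{lem:vector} is very large, and our argument is not suited to this.

\end{document}
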